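\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\dev}{\mathrm{dev}}

\title{Regular polygons and small Veech groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Veech groups of branched covers of the double regular $q$--gon. When there are enough branch points, we prove that the critical exponent is at most $\frac12+o(1)$ as the prime $q$ tends to infinity. It follows that the critical exponents of nonelementary Veech groups containing a parabolic element have infimum exactly $\frac12$.
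\end{abstract}

\maketitle

\section{Introduction}

The derivatives of the orientation preserving affine homeomorphisms of a closed translation surface $X$ form a discrete group $\SL(X)<\SL_2(\R)$, the {\em Veech group} of $X$. Its size is measured by the {\em critical exponent} $\delta$, for which the number of elements of norm at most $R$ grows like $R^{2\delta}$; see \S\ref{S:exponents}. Lattices have $\delta=1$, and elementary groups have $\delta\le\frac12$.

Little is known between these extremes. Hubert, Masur, Schmidt and Zorich \cite{HMSZ} ask which Fuchsian groups are Veech groups, and in particular whether a nonelementary Veech group can be so small that its limit set is not the whole circle. We are concerned with the corresponding question about growth.

\begin{question}\label{Q:small}
How small can the critical exponent of a nonelementary Veech group be?
\end{question}

Hubert--Schmidt \cite{HS} and McMullen \cite{McM} constructed infinitely generated Veech groups. These contain parabolic elements, as do all Veech groups arising from Thurston's construction with two multitwists, and so they have $\delta>\frac12$ by a theorem of Beardon. Upper bounds are harder, since they must account for affine homeomorphisms that the construction does not exhibit. Lehnert \cite{Leh} proved that $\delta<1$ for certain Hubert--Schmidt groups, and Solan \cite{Sol} proved that every non-lattice Veech group in genus $g$ has $\delta\le1-\varepsilon_g$, for an ineffective $\varepsilon_g>0$. These results separate $\delta$ from $1$, but do not say how close to $\frac12$ it can come. We answer Question~\ref{Q:small} for groups with parabolics by showing that Beardon's bound is sharp.

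\begin{theorem}\label{T:half}
For every $\varepsilon>0$ there is a closed translation surface whose Veech group is nonelementary, contains a parabolic element, and has critical exponent in the interval $(\frac12,\frac12+\varepsilon)$.
\end{theorem}

The surfaces are branched covers of the double regular $q$--gon $Y_q$; see \S\ref{S:polygons}. In fact, the upper bound holds wherever the branch points are placed, provided there are enough of them.

\newcommand{\TCovers}{For every sufficiently large prime $q$ there is an integer $m$ such that every translation cover $X\to Y_q$ branched over at least $m$ points satisfies
\[ \delta(\SL(X))\le\frac12+\frac{2\log\log q}{\log q}.\]}
\begin{theorem}\label{T:covers}
\TCovers
\end{theorem}

Some hypothesis on the branch points is needed, since covers branched over periodic points have lattice Veech groups. In \S\ref{S:examples} we describe examples and deduce Theorem~\ref{T:half}. The proof of Theorem~\ref{T:covers} uses a Galois conjugate of the Veech group of $Y_q$ which contracts vectors almost as rarely as a discrete group does; see \S\ref{S:conjugate}. This limits the number of elements that can bring the branch points back once their conjugate coordinates have become large. The main work, in \S\ref{S:limits} and \S\ref{S:proof}, is to control the elements along which those coordinates stay bounded.

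By Bishop--Jones \cite{BJ}, the conical limit sets of the groups in Theorem~\ref{T:half} have Hausdorff dimension less than $\frac12+\varepsilon$. We do not decide whether their full limit sets are proper subsets of the circle. There are also nonelementary Veech groups without parabolics \cite{HLM}, and we leave open whether one of these can have $\delta\le\frac12$.

\section{Definitions and background}

We write $|\cdot|$ for Euclidean length and $\|\cdot\|$ for the operator norm. The letters $c$ and $C$ denote positive constants which may change from line to line, and which may depend on $q$ unless they are called absolute.

\subsection{Critical exponents}\label{S:exponents}

For a discrete group $\Lambda<\SL_2(\R)$, set
\[ \delta(\Lambda)=\limsup_{R\to\infty}\frac{\log\#\{g\in\Lambda:\|g\|\le R\}}{2\log R}.\]
Commensurable groups have the same exponent. The following is due to Beardon \cite{Bea}.

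\begin{theorem}\label{T:Beardon}
If $\Lambda$ is nonelementary and contains a parabolic element, then $\delta(\Lambda)>\frac12$.
\end{theorem}

\subsection{Regular polygons}\label{S:polygons}

Let $q\ge5$ be prime. The surface $Y=Y_q$ is obtained by gluing two regular $q$--gons along parallel sides. It has genus $(q-1)/2$ and one cone point. Set $\mu=2\cos(\pi/q)$ and $K=\mathbb Q(\mu)$. Veech \cite{Vee} computed the affine group; see also \cite{AH}.

\begin{theorem}\label{T:Veech}
After a linear map is applied to $Y$, the derivative identifies its orientation preserving affine group with the Hecke group $\Gamma$ generated by
\[ S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\quad\mbox{and}\quad T=\begin{pmatrix}1&\mu\\0&1\end{pmatrix}.\]
\end{theorem}

We use this normalization, and rescale so that some saddle connection has holonomy $(1,0)$. Then $(0,1)$ is also a period. The sides of a regular $q$--gon span a two-dimensional vector space over $K$, so all periods of $Y$ lie in $K^2$. For a finite set $P\subset Y$, let $\Gamma_P<\Gamma$ be its setwise stabilizer.

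Let $d$ be the flat distance on $Y$, and let $r_0$ be one third of the length of the shortest saddle connection. Affine maps send geodesics to geodesics. Two points are joined by at most one geodesic of length at most $r_0$. Such a geodesic realizes their distance and consists of at most two straight segments. We place the two convex polygons disjointly in the plane, and for $Z\subset Y$ we write $Z^\flat\subset\R^2$ for the preimage of $Z$ in their union.

\subsection{Words and syllables}\label{S:words}

Put $[j]=\sin(j\pi/q)/\sin(\pi/q)\in\mathbb Z[\mu]$ and
\[ A_j=-(TS)^jS=\begin{pmatrix}[j]&[j+1]\\{[j-1]}&[j]\end{pmatrix},\qquad 1\le j\le q-1.\]
Then $A_1=T$, and $A_{q-j}$ is the transpose of $A_j$. A {\em word} is a product, possibly empty, of the {\em letters} $A_j$. The group $\Gamma/\pm I$ is the free product of the cyclic groups generated by $S$ and $TS$. Hence distinct words are distinct matrices, and every element of $\Gamma$ has the form
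\begin{equation}\label{E:normal}
\pm S^aWS^b,\qquad W\mbox{ a word},\quad a,b\in\{0,1\}.
\end{equation}
A {\em syllable} is a letter $A_j$ with $2\le j\le q-2$, or a positive power of $A_1$, or a positive power of $A_{q-1}$. A sequence of syllables is {\em admissible} if no two consecutive terms are both powers of $A_1$ or both powers of $A_{q-1}$. Every word is the product of a unique admissible sequence.

\begin{lemma}\label{L:syllables}
For $s>1$, the sum of $\|a\|^{-s}$ over all syllables is finite. If $a_1,\dots,a_n$ is admissible and $0\le k\le n$, then
\[ \|a_n\cdots a_1\|\ge c\,2^{n/2}\quad\mbox{and}\quad\|a_n\cdots a_1\|\ge c\,\|a_n\cdots a_{k+1}\|\,\|a_k\cdots a_1\|.\]
\end{lemma}
\begin{proof}
The first assertion holds because $\|T^n\|\ge n$. A product of two consecutive syllables has all entries at least $1$, which gives the first inequality. For the second, the norm of a nonnegative matrix is comparable to the sum of its entries. For $a_n\cdots a_1$ this sum is $x\cdot y$, where $x$ lists the column sums of $a_n\cdots a_{k+1}$ and $y$ lists the row sums of $a_k\cdots a_1$. If $a_{k+1}$ or $a_k$ is one of $A_2,\dots,A_{q-2}$, then the two coordinates of $x$ or of $y$ are comparable. Otherwise one of them is upper triangular and the other is lower triangular, and the larger coordinates of $x$ and $y$ occur in the same position. In both cases $x\cdot y\ge c|x||y|$.
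\end{proof}

\subsection{Conjugate coordinates}\label{S:coordinates}

Let $\sigma\colon K\to\R$ be the embedding with $\mu^\sigma=2\cos(3\pi/q)$. We have
\[ [j]^\sigma=\frac{\sin(3j\pi/q)}{\sin(3\pi/q)}=[j]\,\frac{3-4\sin^2(j\pi/q)}{3-4\sin^2(\pi/q)},\]
so $|[j]^\sigma|\le[j]$ for $0\le j\le q$. By \eqref{E:normal},
\begin{equation}\label{E:dominate}
\|g^\sigma\|\le\|g\|\quad\mbox{for all }g\in\Gamma.
\end{equation}

Let $\widetilde Y$ be the universal cover, let $o$ be a lift of the cone point, and let $\dev\colon\widetilde Y\to\R^2$ be the developing map with $\dev(o)=0$. Thus $\dev(\gamma x)=\dev(x)+\hol(\gamma)$ for $\gamma\in\pi_1Y$, where $\hol(\gamma)\in K^2$. Define a plane bundle over $Y$ by
\[ B=(\widetilde Y\times\R^2)/\pi_1Y,\qquad\gamma(x,u)=(\gamma x,\,u+\hol(\gamma)^\sigma).\]
The group $\Gamma$ acts on $B$ by $g[x,u]=[\tilde gx,g^\sigma u]$, where $\tilde g$ is the lift of $g$ fixing $o$.

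Using a geodesic triangulation, choose a Lipschitz map $\psi\colon\widetilde Y\to\R^2$ with $\psi(\gamma x)=\psi(x)+\hol(\gamma)^\sigma$. Then $v([x,u])=u-\psi(x)$ is a proper map $B\to\R^2$. Taking $x$ at bounded distance from $o$ and using \eqref{E:dominate}, we find
\begin{equation}\label{E:affine}
|v(ge)-g^\sigma v(e)|\le C\|g\|\quad\mbox{for all }g\in\Gamma,\ e\in B.
\end{equation}

A point $p\in Y$ is {\em rational} if it has a lift $x$ with $\dev(x)\in K^2$. In that case $\hat p=[x,\dev(x)^\sigma]\in B$ does not depend on the lift, and $p\mapsto\hat p$ is $\Gamma$--equivariant. A point fixed by a hyperbolic element $g$ is rational, because $(g-I)\dev(x)$ is a period. In particular, if $\delta(\Gamma_P)>\frac12$, then all points of $P$ are rational. Galois conjugation of flat coordinates is a standard tool; see for example \cite{McM}.

\subsection{Entropy}\label{S:entropy}

Let $G$ be a random variable with countably many values, and write $H(G\mid\F)$ for its conditional entropy. If $Q(g)$ are positive $\F$--measurable weights with $\sum_gQ(g)\le C$, then Gibbs's inequality states that
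\begin{equation}\label{E:Gibbs}
H(G\mid\F)\le\E[-\log Q(G)]+\log C.
\end{equation}
Now let $Q$ be a fixed summable function and let $\xi$ take values in a Polish space. The quantity $\E[-\log Q(G)]-H(G\mid\xi)$ is the relative entropy of the law of $(G,\xi)$ with respect to the product of $Q$ and the law of $\xi$. It is therefore lower semicontinuous under convergence of $(G,\xi)$ in law; see \cite[Lemma~1.4.3]{DE}.

\subsection{Projections}

For a unit vector $\theta$, put $\pi_\theta(x)=\det(\theta,x)$. The {\em $\beta$--energy} of a measure $\nu$ is $I_\beta(\nu)=\iint|x-y|^{-\beta}\,d\nu\,d\nu$. We need the inequality behind Falconer's theorem on exceptional projections \cite{Fal}, and we recall its proof; see \cite[Chapters~3 and~5]{Mat}.

\begin{theorem}\label{T:Falconer}
Let $0<\alpha,\tau<1$. Suppose that a measure $\eta$ on the circle satisfies $\eta(J)\le C_0|J|^\alpha$ for all arcs $J$, and that $\nu$ is a probability measure on a disc of radius $C_0$ in $\R^2$. Then
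\[ \int I_\tau(\pi_\theta\nu)\,d\eta(\theta)\le C\,I_{\tau+1-\alpha}(\nu),\]
where $C$ depends only on $C_0$, $\alpha$ and $\tau$.
\end{theorem}
\begin{proof}
The left side is a constant times $\int|\hat\nu|^2\,d\zeta$, where $\zeta$ is the image of $|r|^{\tau-1}dr\,d\eta(\theta)$ under $(r,\theta)\mapsto r\theta^\perp$. The unit disc about $\xi$ has $\zeta$--measure at most $C(1+|\xi|)^{\tau-1-\alpha}$. If $\varphi$ is a bump function equal to $1$ on the given disc, then $\hat\nu=\hat\nu*\hat\varphi$, so $|\hat\nu|^2\le C|\hat\nu|^2*|\hat\varphi|$. Since $\hat\varphi$ decays rapidly, $\int|\hat\nu|^2d\zeta\le C\int|\hat\nu(\xi)|^2|\xi|^{\tau-1-\alpha}d\xi$. The last integral is a constant times $I_{\tau+1-\alpha}(\nu)$.
\end{proof}

\section{Examples}\label{S:examples}

We first recall the relation between covers and marked points, which is also the basis of the construction in \cite{HS}.

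\begin{lemma}\label{L:commensurable}
If $X\to Y$ is a translation cover with branch locus $P$, then $\SL(X)$ and $\Gamma_P$ are commensurable.
\end{lemma}
\begin{proof}
The periods of $Y$ have rank $q-1$, so $Y$ is {\em primitive}: it covers no translation surface of smaller genus. M\"oller \cite[Theorem~2.6]{Mol} proved that the Veech group of a cover of a primitive surface of genus at least two lies in the Veech group of that surface. Thus $\SL(X)<\Gamma$. The affine group of $X$ permutes the finitely many translation covering maps $\pi\colon X\to Y$ by $\pi\mapsto Df\circ\pi\circ f^{-1}$. A finite index subgroup therefore descends to $Y$, and it preserves $P$. Conversely, $Y$ has finitely many covers of given degree branched over $P$, so a finite index subgroup of $\Gamma_P$ lifts to $X$.
\end{proof}

\subsection{Example 1}
Powers of $T$ and of its transpose act as multitwists in the horizontal and vertical cylinders of $Y$. Consider the points whose heights in their horizontal and vertical cylinders are rational multiples of the heights of those cylinders. They are dense, and each is fixed by a power of both multitwists. Let $P$ consist of an even number of these points, at least $m$, and let $X$ be a double cover branched over $P$. By Lemma~\ref{L:commensurable}, $\SL(X)$ contains two parabolic elements with different fixed directions, and so it is nonelementary. Theorems~\ref{T:Beardon} and~\ref{T:covers} give
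\[ \frac12<\delta(\SL(X))\le\frac12+\frac{2\log\log q}{\log q}.\]
Taking $q$ large, we see that Theorem~\ref{T:half} follows from Theorem~\ref{T:covers}.

\subsection{Example 2}
A hyperbolic element $g\in\Gamma$ is pseudo-Anosov, so it has infinitely many periodic points. Branching over enough of them gives a surface whose Veech group contains a power of $g$ and satisfies the bound of Theorem~\ref{T:covers}.

\section{The conjugate group rarely contracts}\label{S:conjugate}

We begin with an estimate for discrete sets of matrices.

\begin{lemma}\label{L:separated}
Let $U$ be a neighborhood of $I$ in $\SL_2(\R)$, and suppose $M\subset\SL_2(\R)$ satisfies $g'g^{-1}\notin U$ for all distinct $g,g'\in M$. Then for $1<s\le2$ and every unit vector $w$,
\[ \sum_{g\in M}\|g\|^{-s}|gw|^{-1}\le\frac{C_U}{(s-1)^2}.\]
In particular, such a bound holds for $M=\Gamma$.
\end{lemma}
\begin{proof}
For a small neighborhood $V$ of $I$, the sets $Vg$ are disjoint, and the summand varies by a bounded factor on each of them. The sum is thus bounded by a multiple of the corresponding Haar integral. In Cartan coordinates this integral is a constant times
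\[ \int_0^\infty e^{-sr}\sinh(2r)\int_0^{2\pi}\frac{d\phi}{(e^{2r}\cos^2\phi+e^{-2r}\sin^2\phi)^{1/2}}\,dr\le C\int_0^\infty(1+r)e^{(1-s)r}\,dr.\qedhere\]
\end{proof}

Lemma~\ref{L:separated} does not apply to $\Gamma^\sigma$, but its conclusion survives for an exponent close to $1$.

\begin{proposition}\label{P:conjugate}
If $q$ is sufficiently large and $s=1+3\log\log q/\log q$, then
\[ \sup_{|w|=1}\ \sum_{g\in\Gamma}\|g\|^{-s}|g^\sigma w|^{-1}<\infty.\]
\end{proposition}
\begin{proof}
All constants in this proof are absolute. By \eqref{E:normal}, it suffices to sum over words. Let $J=\lfloor q/10\rfloor$. Call $A_j$ {\em large} if $J<j<q-J$, and call a word {\em small} if it has no large letter.

We first treat small words. We have $0=[0]^\sigma<1=[1]^\sigma<\dots<[J+1]^\sigma$. For $1\le j\le J$, the matrix $A_j^\sigma$ therefore maps the open positive quadrant onto the sector with slopes between $[j-1]^\sigma/[j]^\sigma$ and $[j]^\sigma/[j+1]^\sigma$. Since the determinants are positive, these are consecutive sectors below the diagonal. The matrices $A_{q-j}^\sigma$ give their mirror images.

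Let $W\ne W'$ be small words. If neither is a prefix of the other, then $(W^{-1}W')^\sigma$ maps the open quadrant off itself. If one is a prefix of the other, then $(W^{-1}W')^\sigma$ has an off-diagonal entry of absolute value at least $1$. In both cases it lies outside an absolute neighborhood of $I$. The set of small words is invariant under transposition, so the same holds for $(W'W^{-1})^\sigma$. Lemma~\ref{L:separated} and \eqref{E:dominate} now give
\begin{equation}\label{E:small}
\sum_{W\text{ small}}\|W\|^{-s}|W^\sigma w|^{-1}\le\frac{C}{(s-1)^2}\,|w|^{-1}\quad\mbox{for all }w\ne0.
\end{equation}

Next, for a unit vector $w$ we have $A_j^\sigma w=(x_j,x_{j-1})$, where
\[ x_j=[j]^\sigma w_1+[j+1]^\sigma w_2=r\sin(3\pi j/q+\phi)\]
for some $r\ge0$ and $\phi$. As $(x_0,x_{-1})=(w_2,-w_1)$, we have $r\ge1/\sqrt2$. Hence $|A_j^\sigma w|\ge c\max\{|\sin(3\pi j/q+\phi)|,1/q\}$. The angles $3\pi j/q$ are distinct multiples of $\pi/q$ modulo $\pi$, so
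\begin{equation}\label{E:large}
\sum_j|A_j^\sigma w|^{-1}\le Cq\log q\;|w|^{-1}\quad\mbox{for all }w\ne0.
\end{equation}

Every word is uniquely of the form $W=W_nL_nW_{n-1}\cdots L_1W_0$, with small words $W_i$ and large letters $L_i$. All entries of a large letter are at least $cq$. Comparing sums of entries, we get $\|W\|\ge\frac12(cq)^n\prod_i\|W_i\|$. We sum over the factors from left to right, using \eqref{E:small} and \eqref{E:large} alternately. For $|w|=1$ this yields
\[ \sum_W\|W\|^{-s}|W^\sigma w|^{-1}\le\frac{C}{(s-1)^2}\sum_{n\ge0}\left(\frac{Cq^{1-s}\log q}{(s-1)^2}\right)^n.\]
The ratio of this geometric series is $C/(3\log\log q)^2$, which is less than $1$ for large $q$.
\end{proof}

\begin{remark}
Averaging negative powers of the length of a vector, as in Lemma~\ref{L:separated}, is a technique of Eskin--Margulis--Mozes \cite{EMM}.
\end{remark}

\section{Limits of marked points}\label{S:limits}

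From now on, we fix $q$ and $s$ as in Proposition~\ref{P:conjugate}, and a number $t>s$. We will derive a contradiction from the following assumption:
\begin{equation}\label{E:assume}
\mbox{there are arbitrarily large finite sets $P\subset Y$ with }\delta(\Gamma_P)>t/2.
\end{equation}

For a finite set $P$ of at least two rational points, define
\[ \Phi_1(P)=\frac1{1+\max_{p\in P}|v(\hat p)|},\qquad\Phi_2(P)=\frac1{(\#P)^2}\sum_{p\ne p'\in P}\frac1{d(p,p')}.\]
The {\em state} of $P$ is the triple $\omega(P)=(\hat P,\rho_1,\rho_2)$, where $\rho_i(g)=\Phi_i(gP)/\Phi_i(P)$ for $g\in\Gamma$. By \eqref{E:affine}, and because $g$ is $\|g\|$--bi-Lipschitz on $Y$, we have
\begin{equation}\label{E:ratio}
(C\|g\|)^{-1}\le\rho_i(g)\le C\|g\|.
\end{equation}
We regard $\hat P$ as a closed subset of the one-point compactification $B\cup\{\infty\}$, with the Hausdorff topology, and use pointwise convergence for the $\rho_i$. The closure of the set of states is then compact and metrizable. The group $\Gamma$ acts on it continuously, with $(g\rho)(h)=\rho(hg)/\rho(g)$, and $\omega(gP)=g\omega(P)$.

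Let $\Omega$ be the closed invariant set of all limits of states $\omega(P_n)$ with $\#P_n\to\infty$. Call $(\hat Z,\rho_1,\rho_2)\in\Omega$ {\em escaping} if $\infty\in\hat Z$. Otherwise $\hat Z$ is a compact subset of $B$, and we write $Z$ for its projection to $Y$. In that case, call the state {\em thin} if $Z$ has lower box dimension less than $1$.

\begin{lemma}\label{L:weights}
There is a constant $C$ such that $\sum_{g\in\Gamma}\|g\|^{-s}\rho_1(g)\le C$ for every escaping state, and $\sum_{g\in\Gamma}\|g\|^{-s}\rho_2(g)\le C$ for every thin state.
\end{lemma}
\begin{proof}
Write the state as a limit of $\omega(P_n)$ with $\#P_n\to\infty$. If it is escaping, the longest of the vectors $v(\hat p)$, for $p\in P_n$, tends to infinity. Along a subsequence its direction converges to a unit vector $w$. Then \eqref{E:affine} gives $\rho_1(g)\le|g^\sigma w|^{-1}$, and Proposition~\ref{P:conjugate} applies.

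Suppose the state is thin. If $N$ balls of radius $r$ cover $Z$, then $N$ balls of radius $2r$ cover $P_n$ for large $n$. By Cauchy--Schwarz, $\liminf\Phi_2(P_n)\ge1/(4rN)$. Since $rN$ can be made arbitrarily small, $\Phi_2(P_n)\to\infty$.

Fix a finite set $M\subset\Gamma$. If $p\ne p'$ are close enough, depending on $M$, then every $g\in M$ maps the shortest geodesic between them to a geodesic of length at most $r_0$. Hence $d(gp,gp')\ge\frac12|gw|\,d(p,p')$, where $w$ is the direction of the longer segment of the geodesic. Applying Lemma~\ref{L:separated} to these pairs and bounding the other pairs trivially, we obtain
\[ \sum_{g\in M}\|g\|^{-s}\Phi_2(gP_n)\le C\,\Phi_2(P_n)+C_M.\]
Divide by $\Phi_2(P_n)$, let $n\to\infty$, and then let $M$ exhaust $\Gamma$.
\end{proof}

We will consider stationary processes $(g_k,\omega_k)_{k\in\mathbb Z}$ with $g_k\in\Gamma$ and $\omega_k=g_k\omega_{k-1}$. Define $G_k$ by $G_0=I$ and $G_k=g_kG_{k-1}$ for all $k\in\mathbb Z$, so that $\omega_k=G_k\omega_0$. The {\em past} $\F^-$ is the $\sigma$--algebra generated by $\omega_0,g_0,g_{-1},\dots$, and the {\em future} $\F^+$ is generated by $\omega_0,g_1,g_2,\dots$. Set
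\[ \lambda=\lim_{k\to\infty}\tfrac1k\,\E\log\|G_k\|,\qquad h^+=H(g_1\mid\F^-),\qquad h^-=H(g_0\mid\F^+).\]
If $(g_k)$ is an admissible sequence of syllables, then $\lambda>0$ and $G_k$ determines $g_1,\dots,g_k$. The chain rule then gives
\begin{equation}\label{E:chain}
H(G_k\mid\F^-)=kh^+\quad\mbox{and}\quad H(G_{-k}\mid\F^+)=kh^-\quad\mbox{for }k\ge1.
\end{equation}

\begin{proposition}\label{P:process}
Assuming \eqref{E:assume}, there is an ergodic stationary process as above such that $(g_k)$ is an admissible sequence of syllables, $\omega_k\in\Omega$, $\E\log\|g_1\|<\infty$, and
\[ h^++h^-\ge2t\lambda.\]
\end{proposition}
\begin{proof}
Take $P$ as in \eqref{E:assume}. Sort the elements of $\Gamma_P$ of norm at most $R$ by the sign and the exponents $a,b$ in \eqref{E:normal}, and by the number of syllables of $W$, which is $O(\log R)$. For arbitrarily large $R$, we obtain a set $\mathcal W$ of at least $R^t$ words of norm at most $R$. They all have the same number $n$ of syllables, and they all carry one translate $P'$ of $P$ to one translate $P''$. By Lemma~\ref{L:syllables},
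\[ R^{t-s}\le\sum_{W\in\mathcal W}\|W\|^{-s}\le C^n,\]
so $\log R\le Cn$, with $C$ independent of $P$.

Choose $a_n\cdots a_1\in\mathcal W$ uniformly at random, and put $a_j=I$ for $j\notin[1,n]$. Define $P_j$ by $P_0=P'$ and $P_j=a_jP_{j-1}$. Independently choose $i\in\{0,\dots,n-1\}$ uniformly, and set $(g_k,\omega_k)=(a_{i+k},\omega(P_{i+k}))$. Lemma~\ref{L:syllables} gives $\E\log\|g_k\|\le(\log R)/n+C\le C'$, so the laws of these processes are tight. Let $\#P$ and $R$ tend to infinity and pass to a limit in law. Since $n\to\infty$, the limit is stationary, $(g_k)$ is an admissible sequence of syllables, $\omega_k\in\Omega$, and $\E\log\|g_1\|<\infty$.

To estimate the entropy, fix $k\ge1$ and return to the finite stage. Let $b_j=a_{j+k}\cdots a_{j+1}$ and
\[ D_j=t\,\E\log\|b_j\|-H(b_j\mid a_l,\ l\le j).\]
As $j$ runs through a residue class modulo $k$, the entropies add up to $\log\#\mathcal W\ge t\log R$, while $\sum\log\|b_j\|\le\log R+C(n/k+2)$ by Lemma~\ref{L:syllables}. Summing over the classes gives $\sum_jD_j\le C(n+2k)$, with $C$ independent of $k$.

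The function $Q(b)=\|b\|^{-t}$ is summable over products of at most $k$ syllables, so $D_j\ge-C_k$ by \eqref{E:Gibbs}. Also $D_j=0$ unless $-k<j<n$. The average of $D_0,\dots,D_{n-1}$ is therefore at most $C+o(1)$. Because $P'$ is fixed, the past of the process is determined by $i$ and the $a_l$ with $l\le i$. Conditioning on less information increases entropy, so
\[ t\,\E\log\|G_k\|-H(G_k\mid\F^-)\le C+o(1).\]
By the semicontinuity in \S\ref{S:entropy}, the left side is at most $C$ for the limiting process. Dividing by $k$ and using \eqref{E:chain}, we get $h^+\ge t\lambda$. Because $P''$ is also fixed, the same argument with the words read in the opposite order gives $h^-\ge t\lambda$.

Up to null sets, invariant events belong to both $\F^-$ and $\F^+$. Thus $h^+$ and $h^-$, like $\lambda$, are the averages of their values on the ergodic components, and one of those components has the required properties.
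\end{proof}

\begin{lemma}\label{L:thick}
For the process of Proposition~\ref{P:process}, almost surely $\omega_0$ is neither escaping nor thin.
\end{lemma}
\begin{proof}
Both conditions are $\Gamma$--invariant, so each has probability $0$ or $1$. Suppose one of them has probability $1$, and let $\rho^{(k)}$ be the corresponding function $\rho_1$ or $\rho_2$ of the state $\omega_k$. Apply \eqref{E:Gibbs} with $Q(g)=\|g\|^{-s}\rho^{(0)}(g)$. By Lemma~\ref{L:weights} and \eqref{E:chain},
\[ kh^\pm\le s\,\E\log\|G_{\pm k}\|-\E\log\rho^{(0)}(G_{\pm k})+\log C.\]
These expectations are finite by \eqref{E:ratio}. By stationarity, $\E\log\|G_{-k}\|=\E\log\|G_k\|$, and $\rho^{(0)}(G_{-k})$ has the same law as $\rho^{(k)}(G_k^{-1})=1/\rho^{(0)}(G_k)$. The terms involving $\rho^{(0)}$ thus cancel when the two inequalities are added. This gives $h^++h^-\le2s\lambda<2t\lambda$, a contradiction.
\end{proof}

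\begin{remark}
Solan \cite{Sol} also bounds critical exponents by passing to a limit of invariant measures of large entropy. There the entropy tends to its maximum, and measure rigidity identifies the limit. Here the entropy is only slightly more than half of its maximum, and Theorem~\ref{T:Falconer} will take the place of measure rigidity.
\end{remark}

\section{Many branch points force slow growth}\label{S:proof}

We now complete the proof of the second theorem from the introduction.

\medskip
\noindent{\bf Theorem~\ref{T:covers}.} {\em \TCovers}

We continue to assume \eqref{E:assume}, and take the process of Proposition~\ref{P:process}. Replacing $(g_k,\omega_k)$ by $(g_{1-k}^{-1},\omega_{-k})$ interchanges $h^+$ and $h^-$, so we may assume that
\[ h^+\ge t\lambda.\]
The $g_k$ may now be inverses of syllables. It remains true that $G_k$ determines $g_1,\dots,g_k$, that \eqref{E:chain} holds, and that
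\begin{equation}\label{E:growth}
\|G_{k+j}\|\ge c\,2^{j/2}\|G_k\|\quad\mbox{for }j,k\ge0.
\end{equation}
By Lemma~\ref{L:thick}, the states $\omega_k$ determine compact sets $\hat Z_k=G_k\hat Z_0\subset B$ whose projections $Z_k\subset Y$ have lower box dimension at least $1$. By Oseledets's theorem, there are almost surely linearly independent unit vectors $\theta^+$ and $\theta^-$, spanning equivariant lines, such that as $k\to\infty$,
\begin{equation}\label{E:Oseledets}
\|G_{\pm k}\|=e^{\lambda k+o(k)}\quad\mbox{and}\quad|G_{\pm k}\theta^\pm|=e^{-\lambda k+o(k)}.
\end{equation}
Fix $\alpha$ with $\frac12<\alpha<\min\{1,t/2\}$. We first show that the past leaves $\theta^+$ well spread out.

\begin{lemma}\label{L:Frostman}
There is an event $\mathcal G$ of probability at least $\frac34$ such that, almost surely, for every arc $J$,
\[ \Prob(\mathcal G\mbox{ and }\theta^+\in J\mid\F^-)\le C|J|^\alpha.\]
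\end{lemma}
\begin{proof}
Let $p_k$ be the conditional probability, given $\F^-$, of the value taken by $G_k$. Then $-\log p_k$ is a Birkhoff sum of a function with mean $h^+$. Given $\varepsilon>0$, we can therefore choose $C$ so that the event $\mathcal G$ on which
\[ p_k\le Ce^{-(h^+-\varepsilon)k},\qquad\|G_k\|\le Ce^{(\lambda+\varepsilon)k},\qquad|G_k\theta^+|\le Ce^{-(\lambda-\varepsilon)k}\]
hold for all $k\ge0$ has probability at least $\frac34$. Let $J$ have length $e^{-2\lambda k}$, and fix $w\in J$. If $\mathcal G$ holds and $\theta^+\in J$, then $|G_kw|\le2Ce^{-(\lambda-\varepsilon)k}$. By Lemma~\ref{L:separated} with exponent $1+\varepsilon$, this leaves at most
\[ C'e^{(1+\varepsilon)(\lambda+\varepsilon)k-(\lambda-\varepsilon)k}=C'e^{O(\varepsilon)k}\]
possibilities for $G_k$. The conditional probability is thus at most $C''e^{-(h^+-O(\varepsilon))k}$. Since $h^+>2\alpha\lambda$, it suffices to take $\varepsilon$ small.
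\end{proof}

\begin{lemma}\label{L:proper}
Almost surely $Z_0\ne Y$.
\end{lemma}
\begin{proof}
Let $\lambda_\sigma$ be the top Lyapunov exponent of $G_k^\sigma$. For a fixed unit vector $w$, apply \eqref{E:Gibbs} with $Q(g)=\|g\|^{-s}|g^\sigma w|^{-1}$. Proposition~\ref{P:conjugate} gives $h^+\le s\lambda+\lambda_\sigma$, so $\lambda_\sigma>0$. Hence there is almost surely a nonzero linear form $\ell$ such that $|G_k^\sigma u|\to\infty$ whenever $\ell(u)\ne0$.

Suppose $[x,u],[x',u']\in\hat Z_0$, where $x$ and $x'$ are equal or are joined by a straight segment in the direction $\theta^+$. Then
\[ G_k^\sigma(u-u')=v(G_k[x,u])-v(G_k[x',u'])+\psi(\tilde G_kx)-\psi(\tilde G_kx').\]
The difference of the last two terms tends to $0$ by \eqref{E:Oseledets}. The stationary sequence $\max_{\hat Z_k}|v|$ is almost surely bounded along a subsequence. It follows that $\ell(u)=\ell(u')$.

Let $\Theta$ be the set of unoriented directions $\theta$ for which some nonzero linear form $\ell$ satisfies $\ell(u)=\ell(u')$ for all such pairs, with $\theta$ in place of $\theta^+$. This set is determined by $\hat Z_0$, and we have shown that it contains $\theta^+$ almost surely. We claim that if $Z_0=Y$, then $\#\Theta\le2$. By Lemma~\ref{L:Frostman}, the claim implies that $\mathcal G\cap\{Z_0=Y\}$ is null. The event $Z_0=Y$ is invariant, so the lemma follows by ergodicity.

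To prove the claim, suppose $Z_0=Y$ and $\theta_1,\theta_2,\theta_3\in\Theta$ are distinct, with forms $\ell_1,\ell_2,\ell_3$. For each $x\in\widetilde Y$ there is some $u$ with $[x,u]\in\hat Z_0$, and the numbers $\ell_i(u)$ depend only on $x$. If two of the forms were proportional, say $\ell_1$ and $\ell_2$, then $\ell_1(u)$ would be constant along two directions, and hence constant on the connected complement of the cone points. Then $\ell_1$ would annihilate every $\hol(\gamma)^\sigma$. This is impossible, since $(1,0)$ and $(0,1)$ are periods.

The forms are thus pairwise independent, and $u=u(x)$ is a function of $x$. It is locally bounded and has closed graph, so it is continuous. Scale the forms so that $\ell_1+\ell_2=\ell_3$. On a Euclidean disc in $\widetilde Y$, choose linear coordinates such that $x_1$, $x_2$ and $x_1+x_2$ are constant along $\theta_1$, $\theta_2$ and $\theta_3$, respectively. The functions $\ell_i(u)$ then satisfy an equation
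\[ f_1(x_1)+f_2(x_2)=f_3(x_1+x_2).\]
Applying $\partial_1\partial_2$ in the sense of distributions shows that $f_3$ is affine, and hence so are $f_1$ and $f_2$. The derivative of $u$ is therefore a constant matrix $L$ away from the cone points. Since $u(\gamma x)=u(x)+\hol(\gamma)^\sigma$, we get $\hol(\gamma)^\sigma=L\,\hol(\gamma)$ for all $\gamma$. The periods $(1,0)$ and $(0,1)$ force $L=I$. The period $T(0,1)=(\mu,1)$ then gives $\mu^\sigma=\mu$, which is false.
\end{proof}

\begin{lemma}\label{L:porous}
Almost surely $Z_0$ has upper box dimension less than $2$.
\end{lemma}
\begin{proof}
There is no saddle connection in the direction $\theta^-$, since its images under $G_{-k}$ would be arbitrarily short. The flow in this direction is therefore minimal, and sufficiently long segments in this direction are $r$--dense for any given $r>0$; see \cite{MT}. By Lemma~\ref{L:proper}, there are $r,L>0$ for which the following event has positive probability: every straight segment of length $L$ in the direction $\theta^-$ contains a point at distance more than $r$ from $Z_0$. By ergodicity, almost surely the shifted event occurs at a set of times $k\ge0$ of positive density. Call these times {\em good}. We fix such a realization, and allow constants to depend on it.

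Since $\theta^\pm$ are independent and $|G_k\theta^+|\to0$, we have $|G_k\theta^-|\ge c\|G_k\|$. Let $k$ be good. A segment in the direction $\theta^-$ of length $C/\|G_k\|$ is mapped by $G_k$ to a segment of length at least $L$. It therefore contains a point at distance more than $r/\|G_k\|$ from $Z_0$.

A small square in the plane contains a disc of comparable size which lies either in the interior of one of the two convex polygons or outside both. Consequently there are an integer $b$ and integers $n_k=\log_2\|G_k\|+O(1)$ such that, for large good $k$, every dyadic square of side $2^{-n_k}$ contains a dyadic square of side $2^{-n_k-b}$ missing $Z_0^\flat$. By \eqref{E:growth} and \eqref{E:Oseledets}, these $n_k$ form a set of positive lower density, and so does a maximal $b$--separated subset of them. Thus at most $C4^n(1-4^{-b})^{cn}$ dyadic squares of side $2^{-n}$ meet $Z_0^\flat$.
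\end{proof}

It remains to rule out dimensions in $[1,2)$. The next lemma says that $Z_0$ is evenly spread at all scales, and that its projection along $\theta^+$ has at most half its dimension.

\begin{lemma}\label{L:regular}
There is a number $\Delta\in[1,2)$ such that for every $\varepsilon>0$, the following hold with probability tending to $1$ as $k\to\infty$, where $r_k=e^{-\lambda k}$.
\begin{enumerate}
\item If $F$ is a maximal $r_k$--separated subset of $Z_0$, then every ball of radius $r\ge r_k$ contains at most $r_k^{-\varepsilon}r^\Delta\,\#F$ points of $F$.
\item The set $\pi_{\theta^+}(Z_0^\flat)$ is covered by at most $r_k^{-\Delta/2-\varepsilon}$ intervals of length $r_k^{1-\varepsilon}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For integers $i\le j$, call a subset of $Y$ {\em $(i,j)$--small} if any two of its points are joined by a geodesic $\gamma$ such that both $G_i\gamma$ and $G_j\gamma$ have length at most $r_0$. Let $N_{i,j}$ be the least number of $(i,j)$--small sets covering $Z_0$. Transporting covers by $G_i$ shows that this family of random variables is stationary.

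Short geodesics are unique, so the intersection of an $(i,j)$--small set and a $(j,k)$--small set is $(i,k)$--small. Thus $N_{i,k}\le N_{i,j}N_{j,k}$. Also $N_{0,k}\le C\|G_k\|^2$. By Kingman's theorem, $\frac1k\log N_{0,k}$ converges almost surely to a constant, which we write as $\lambda\Delta/2$. By stationarity, $(j-i)^{-1}\log N_{i,j}\to\lambda\Delta/2$ in probability as $j-i\to\infty$.

For every vector $u$ we have
\begin{equation}\label{E:det}
|\det(\theta^\pm,u)|\le|G_{\pm k}\theta^\pm|\,|G_{\pm k}u|.
\end{equation}
Together with \eqref{E:Oseledets}, this shows that the longer of $G_k\gamma$ and $G_{-k}\gamma$ has length $e^{\lambda k+o(k)}$ times that of $\gamma$, uniformly over geodesics $\gamma$. Hence $(-k,k)$--small sets have diameter at most $r_ke^{o(k)}$, and sets of diameter at most $r_ke^{-o(k)}$ are $(-k,k)$--small. Therefore $\#F=N_{-k,k}\,e^{o(k)}$, and so
\begin{equation}\label{E:count}
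\#F=r_k^{-\Delta+o(1)}\quad\mbox{in probability.}
\end{equation}
This holds almost surely along a subsequence, so Lemmas~\ref{L:thick} and~\ref{L:porous} give $1\le\Delta<2$.

For $0\le j\le k$, a ball of radius $r_j$ is covered by $e^{o(k)}$ sets that are $(-j,j)$--small. Intersect these with optimal covers of $Z_0$ by $(-k,-j)$--small sets and by $(j,k)$--small sets. The intersections are $(-k,k)$--small, so the ball contains at most
\[ e^{o(k)}N_{-k,-j}N_{j,k}\]
points of $F$. Fix a large integer $n$. Simultaneously for the finitely many values $j=\lfloor ik/n\rfloor$, $0\le i\le n$, this bound is $(r_j/r_k)^\Delta r_k^{o(1)}$ in probability. Rounding an arbitrary radius in $[r_k,1]$ up to one of these $r_j$ costs a factor of at most $Cr_k^{-\Delta/n}$. With \eqref{E:count}, this proves (1), the case $r>1$ being trivial.

For (2), cut the polygons into boundedly many convex pieces of diameter at most $r_0$. Suppose $x$ and $x'$ lie in one piece and project into one $(0,k)$--small set. The segment between them is the unique short geodesic joining their images, so $|G_k(x-x')|\le r_0$. By \eqref{E:det}, $|\pi_{\theta^+}(x-x')|\le r_0|G_k\theta^+|$. Thus $CN_{0,k}$ intervals of length $r_ke^{o(k)}$ cover $\pi_{\theta^+}(Z_0^\flat)$.
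\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:covers}]
Since $1-\alpha<\frac12\le\Delta/2<1$, we can choose $\tau$ with
\[ \Delta/2<\tau<1\quad\mbox{and}\quad\tau+1-\alpha<\Delta.\]
Let $\varepsilon>0$ be small and $k$ large. With probability at least $\frac12$, the event $\mathcal G$ and both conclusions of Lemma~\ref{L:regular} occur. Fix a past for which Lemma~\ref{L:Frostman} holds and for which this combined event has conditional probability at least $\frac12$. This fixes $Z_0$. Let $\eta$ be the conditional distribution of $\theta^+$, restricted to the combined event. It has mass at least $\frac12$, and $\eta(J)\le C|J|^\alpha$ with $C$ independent of $k$.

Choose $F$ as in Lemma~\ref{L:regular}, and lift each of its points to $Z_0^\flat$. Let $\nu$ be the average of the normalized area measures on the discs of radius $r_k$ about these lifts. By Lemma~\ref{L:regular}(1), and since $\Delta<2$, every disc of radius $r>0$ has $\nu$--measure at most $Cr_k^{-\varepsilon}r^\Delta$. As $\tau+1-\alpha<\Delta$, this gives
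\[ I_{\tau+1-\alpha}(\nu)\le Cr_k^{-\varepsilon}.\]
By Lemma~\ref{L:regular}(2), for $\eta$--almost every $\theta$ the measure $\pi_\theta\nu$ is carried by at most $r_k^{-\Delta/2-\varepsilon}$ intervals of length $3r_k^{1-\varepsilon}$. Cauchy--Schwarz then gives
\[ I_\tau(\pi_\theta\nu)\ge c\,r_k^{\Delta/2+\varepsilon-\tau(1-\varepsilon)}.\]
Applying Theorem~\ref{T:Falconer} and letting $k\to\infty$, we obtain $\tau(1-\varepsilon)\le\Delta/2+2\varepsilon$. For small $\varepsilon$, this contradicts $\tau>\Delta/2$.

Thus \eqref{E:assume} fails for every $t>s$. Taking $t=1+4\log\log q/\log q$, we find an integer $m$ such that $\delta(\Gamma_P)\le t/2$ whenever $\#P\ge m$. Lemma~\ref{L:commensurable} completes the proof.
\end{proof}

\begin{remark}
Deriving the regularity of an invariant set from submultiplicativity, as in Lemma~\ref{L:regular}, is an idea of Furstenberg \cite{Fur}. The use of a projection theorem to exclude intermediate dimensions follows a strategy of Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} for linear actions on tori. Because the proof passes to a limit, it gives no estimate for $m$.
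\end{remark}

\end{document}
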